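\documentclass[11pt]{article}

\usepackage[margin=1.12in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bc}{\mathbf c}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Pic}{\operatorname{Pic}}
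\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\abs}[1]{\lvert #1\rvert}

\title{Finite variance in the hyperbolic circle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a cofinite Fuchsian group, and let $\cE(s)$ be the normalized
error in counting the points of $\Gamma w$ within distance $s$ of $z$. Whether
$\cE$ has a finite variance and a limiting distribution is a problem going back
to Phillips and Rudnick. We prove that it has both for the modular group when
$z$ is a CM point and $w$ is any algebraic point outside $\Q(z)$. For every
$\Gamma$ and $z$, we prove the same for all $w$ outside a set of Hausdorff
dimension zero. For arbitrary centers, including $z=w$, we lower the bound for
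the mean square on $[0,R]$ from $O(R)$ to $O(\log R)$. The main tool is a
positive kernel concentrated on a spectral window of logarithmic width.
\end{abstract}

\section{Introduction}

Let $\Gamma<\PSL_2(\R)$ be a cofinite Fuchsian group, acting on the hyperbolic
plane $\HH$ with distance $d$. For $z,w\in\HH$, write
\[
 N(s):=\#\{\gamma\in\Gamma: d(z,\gamma w)\leq s\}.
\]
Let $(u_j)$ be an orthonormal basis of the discrete spectrum of the Laplacian
on $\Gamma\backslash\HH$, with eigenvalues $1/4+t_j^2$. Let $h_s$ be the
Selberg transform of the indicator function of a ball of radius $s$. The main
term and the normalized error are
\[
 M(s):=\sum_{t_j\in\ii[0,1/2]}h_s(t_j)u_j(z)\overline{u_j(w)},
 \qquad
 \cE(s):=\ee^{-s/2}\bigl(N(s)-M(s)\bigr).
\]
For $\Gamma=\PSL_2(\Z)$ one has $M(s)=6(\cosh s-1)$. For $\lambda>0$ put
\[
 \Pi_\lambda:=\sum_{t_j=\lambda}u_j(z)\overline{u_j(w)},
 \qquad
 m:=\sum_{\fa}E_\fa(z,\tfrac12)\overline{E_\fa(w,\tfrac12)},
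\]
where $E_\fa$ is the Eisenstein series at the cusp $\fa$. We call the pair
$(z,w)$ \emph{regular} if the following two statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The variance exists, is finite, and is given by
\begin{equation}\label{eq:variance}
 \lim_{R\to\infty}\frac1R\int_0^R\abs{\cE(s)-m}^2\dd s
 =2\pi\sum_{\lambda>0}
 \frac{\coth(\pi\lambda)}{\lambda(\lambda^2+1/4)}\,\Pi_\lambda^2 .
\end{equation}
\item There is a limiting distribution: for some probability measure
$\varrho$ on $\R$ and all bounded continuous $F$,
\[
 \lim_{R\to\infty}\frac1R\int_0^R F(\cE(s))\dd s=\int_\R F\dd\varrho .
\]
\end{enumerate}

The Euclidean analogues of (i) and (ii) are classical. In the hyperbolic plane,
the best general estimate is Cherubini's \cite{Cherubini2018}, which gives
\begin{equation}\label{eq:old}
 \frac1R\int_0^R\abs{\cE(s)}^2\dd s\ll R.
\end{equation}
To our knowledge, no explicit pair of centers has been shown to satisfy (i) or
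(ii) for any $\Gamma$. We give a large family of such pairs.

A point $w\in\HH$ is \emph{quadratic}, or CM, if $[\Q(w):\Q]=2$. It is
\emph{Diophantine} if there is $A>0$ such that
$\abs{Q(w)}\gg\operatorname{ht}(Q)^{-A}$ for every nonzero $Q\in\Z[X]$ of
degree at most two. Here $\operatorname{ht}(Q)$ is the largest absolute value
of a coefficient. By Liouville's inequality, algebraic points of degree at
least three are Diophantine.

\begin{theorem}[Modular surface]\label{thm:modular}
Let $\Gamma=\PSL_2(\Z)$ and let $z$ be quadratic. Suppose that $w$ is either
Diophantine, or quadratic with $\Q(w)\neq\Q(z)$. Then $(z,w)$ is regular. In
particular, this holds for every algebraic $w\in\HH\setminus\Q(z)$.
\end{theorem}

Without arithmetic we cannot name the regular pairs, but the exceptions are
very rare.

\begin{theorem}[Exceptional centers]\label{thm:generic}
Let $\Gamma$ be cofinite and let $z\in\HH$. The set of $w\in\HH$ for which
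$(z,w)$ is not regular has Hausdorff dimension zero.
\end{theorem}

Finally, \eqref{eq:old} can be improved exponentially with no condition on the
centers.

\begin{theorem}[Logarithmic bound]\label{thm:log}
Let $\Gamma$ be cofinite and let $z,w\in\HH$. For $R\geq2$,
\[
 \frac1R\int_0^R\abs{\cE(s)}^2\dd s\ll_{\Gamma,z,w}\log R .
\]
\end{theorem}

We do not prove that the variance is finite when $z=w$. In that case Theorem
\ref{thm:log} is the best we obtain, and Section \ref{s:diagonal} explains why.

\subsection{The variance problem}

For the Gauss circle problem, Cram\'er \cite{Cramer1922} evaluated the mean
square of the error. Heath-Brown \cite{HeathBrown1992} established a limiting
distribution for it. These arguments use exact knowledge of the frequencies
$2\pi\sqrt n$. In the hyperbolic problem the frequencies are the $t_j$, and
almost nothing is known about their spacing.

Selberg's pointwise estimate is $\cE(s)\ll\ee^{s/6}$; see
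\cite[Chapter~12]{Iwaniec2002}. Phillips and Rudnick \cite{PhillipsRudnick1994}
computed the mean of $\cE$ for $z=w$, proved $\Omega$-results, and examined the
variance numerically. Chamizo \cite{Chamizo1996} bounded the mean square on
$[R,R+1]$ by $O(R^2)$ using a large sieve, and Cherubini \cite{Cherubini2018}
reduced this to $O(R)$. A finite variance has been obtained only after
modifying the problem. Wolfe \cite{Wolfe1979} averaged over both centers.
Cherubini and Risager \cite{CherubiniRisager2018} proved analogues of (i) and
(ii) for fractional integrals of $\cE$ of small positive order.

The closest work to Theorem \ref{thm:modular} is that of Chatzakos, Cherubini,
Lester and Risager \cite{CCLR2025}. For Heegner points of different
discriminants, they save a fractional power of $\log T$ in
$\sum_{t_j\sim T}\abs{u_j(z)u_j(w)}$, and deduce a logarithmic improvement of
Selberg's estimate. Their proof combines Waldspurger's formula with fractional
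moments of $L$-functions, in the spirit of
\cite{RadziwillSoundararajan2015,BlomerBrumley2024}. The idea that two such
centers decorrelate is taken from their work. Inserted into the argument for
\eqref{eq:old}, a saving of that size replaces $R$ by a smaller power of $R$,
which is still unbounded.

\begin{remark}
Taking $z=\ii$ and $w=\ii\sqrt2$ in Theorem \ref{thm:modular} shows that
\[
 X^{-1/2}\Bigl(\#\{(a,b,c,d)\in\Z^4: ad-bc=1,\
 2a^2+b^2+2c^2+d^2\leq X\}-3\sqrt2\,X\Bigr)
\]
has a finite variance and a limiting distribution with respect to $\dd X/X$.
\end{remark}

\subsection{Proof plan and the narrow-window viewpoint}

Formally, $\cE$ is a trigonometric series with frequencies $t_j$ and
coefficients of size $t_j^{-3/2}u_j(z)\overline{u_j(w)}$. To bound its mean
square, one groups the frequencies into windows and adds the squares of the
window masses. Near $T$, a window of length one has mass $O(T)$ and there are
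$T$ of them. Each dyadic block therefore contributes $T^{-3}\cdot T\cdot T^2=1$.
About $R$ blocks matter, and this gives \eqref{eq:old}.

An average over $[0,R]$ resolves much shorter windows. To use them we borrow the
device that Lutsko \cite{Lutsko2026} applied to sup norms. One takes a positive
kernel whose transform occupies a window of width $1/L$. Its value at the origin
drops by a factor $L$, and its support grows to radius $L$. Uniform decay of the
spherical function controls the new lattice points until $L$ is a multiple of
$\log T$. On a compact surface the resulting window estimate goes back to
B\'erard \cite{Berard1977}.

For sup norms this gains a logarithm. Here it brings the problem to the edge of
convergence: the block $T=2^k$ now contributes $1/k$. That proves Theorem
\ref{thm:log}, and any further saving of $(\log k)^{1+\varepsilon}$ proves
regularity. We obtain $(\log k)^2$ by localizing a second time, in the Hecke
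eigenvalues. A fourth moment computation shows that the spectral masses at $z$
and at $w$ lie mostly on disjoint sets. No $L$-functions are needed.

Section \ref{s:prelim} collects the spectral and arithmetic preliminaries.
Section \ref{s:variation} reduces regularity to the summability of a square
variation. Section \ref{s:kernel} builds the positive kernels and carries out
both localizations. Section \ref{s:proofs} proves the three theorems and
discusses the diagonal.

\section{Notation and preliminaries}\label{s:prelim}

Implied constants may depend on $\Gamma$ and on the fixed centers. Other
dependence is shown by a subscript. Intervals may be open, closed or half-open,
and may consist of one point.

\subsection{Spectral measures}

Let $\xi$ run over the indices $j$ and the pairs $(\fa,t)$ with $t\in\R$. Put
$(u_\xi,t_\xi)=(u_j,t_j)$ in the first case, with $t_j\geq0$ or
$t_j\in\ii(0,1/2]$. Put $(u_\xi,t_\xi)=(E_\fa(\cdot,\frac12+\ii t),\abs t)$ in
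the second. Let $\dd\xi$ be counting measure on the discrete part and
$\dd t/4\pi$ on each continuous part.

For a smooth, compactly supported radial function $k$ with Selberg transform
$\widehat k$, the pretrace formula \cite[Theorem~7.4]{Iwaniec2002} reads
\begin{equation}\label{eq:pretrace}
 \sum_{\gamma\in\Gamma}k(d(x,\gamma y))
 =\int\widehat k(t_\xi)\,u_\xi(x)\overline{u_\xi(y)}\dd\xi .
\end{equation}
It converges absolutely and locally uniformly. On $(0,\infty)$ define
\[
 \Pi_{x,y}(I)=\int_{t_\xi\in I}u_\xi(x)\overline{u_\xi(y)}\dd\xi,
 \qquad \nu_x=\Pi_{x,x}.
\]
These measures are real. The atoms of $\Pi_{z,w}$ are the numbers
$\Pi_\lambda$. Cauchy--Schwarz and the local Weyl bound
\cite[Proposition~7.2]{Iwaniec2002} give
\begin{equation}\label{eq:weyl}
 \abs{\Pi_{x,y}}(I)^2\leq\nu_x(I)\nu_y(I),
 \qquad \nu_x((0,T])\ll_x T^2\quad(T\geq1).
\end{equation}
We also use the packing bound
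$\#\{\gamma:d(x,\gamma y)\leq s\}\ll_{x,y}\ee^s$.

\subsection{Spherical functions and the transform of a ball}

The spherical function is given by Mehler's formula
\begin{equation}\label{eq:mehler}
 \varphi_t(r)=\frac{\sqrt2}{\pi}\int_0^r
 \frac{\cos(tu)}{\sqrt{\cosh r-\cosh u}}\dd u ,
\end{equation}
and $\abs{\varphi_t}\leq1$ for $t\in\R\cup\ii[0,1/2]$. The transform and its
inverse are
\begin{equation}\label{eq:inversion}
 \widehat k(t)=2\pi\int_0^\infty k(r)\varphi_t(r)\sinh r\dd r,
 \qquad
 k(r)=\frac1{2\pi}\int_0^\infty\widehat k(t)\varphi_t(r)\,t\tanh(\pi t)\dd t .
\end{equation}
If $\widehat k$ is the Fourier transform of a smooth even function supported in
$[-L,L]$, then $k$ is smooth and supported in $r\leq L$.

\begin{lemma}[Uniform spherical decay]\label{lem:decay}
For all $t,r\geq0$ one has $\abs{\varphi_t(r)}\ll(1+tr)^{-1/2}$.
\end{lemma}

\begin{proof}
We may assume $tr\geq2$. For $r-1/t\leq u\leq r$ we have
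$\cosh r-\cosh u\geq(r-u)r/2$, so this part of \eqref{eq:mehler} is
$O((tr)^{-1/2})$. On $[0,r-1/t]$ the weight $(\cosh r-\cosh u)^{-1/2}$ is
increasing and at most $(2t/r)^{1/2}$. The second mean value theorem bounds that
part by $O(t^{-1}(t/r)^{1/2})$.
\end{proof}

Set
\begin{equation}\label{eq:c}
 \bc(t)=\sqrt\pi\,\frac{\Gamma(\ii t)}{\Gamma(3/2+\ii t)},
 \qquad\text{so that}\qquad
 \abs{\bc(t)}^2=\frac{\pi\coth(\pi t)}{t(t^2+1/4)}\quad(t>0).
\end{equation}
The function $\bc(t)-2/(\ii t)$ is smooth on $\R$. The following expansion is
standard \cite{PhillipsRudnick1994,Chamizo1996}. We prove the form we need.

\begin{lemma}[Transform of a ball]\label{lem:ball}
For $s\geq1$ and $t>0$,
\[
 \ee^{-s/2}h_s(t)=2\re\bigl(\bc(t)\ee^{\ii ts}\bigr)
 +O\bigl(s\ee^{-2s}(1+t)^{-3/2}\bigr).
\]
\end{lemma}

\begin{proof}
Let $a(v)=(1-\ee^{-v})^{1/2}$ for $v>0$ and $a(v)=0$ otherwise. Put $b=1-a$,
so that $0\leq b(v)\leq\min(1,\ee^{-v})$. By \eqref{eq:mehler} and Fubini,
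\[
 \ee^{-s/2}h_s(t)
 =2\sqrt2\,\ee^{-s/2}\int_{-s}^s\sqrt{\cosh s-\cosh u}\;\ee^{\ii tu}\dd u
 =2\int_\R a(s-u)a(s+u)\ee^{\ii tu}\dd u .
\]
With $G(u)=b(s-u)b(s+u)$, the derivative of $a(s-u)a(s+u)$ equals
$-a'(s-u)+a'(s+u)+G'(u)$. The beta integral gives
$\int a'(v)\ee^{-\ii tv}\dd v=\ii t\,\bc(t)/2$. Integrating by parts, we get
\[
 \ee^{-s/2}h_s(t)=2\re\bigl(\bc(t)\ee^{\ii ts}\bigr)
 +2\int_\R G(u)\ee^{\ii tu}\dd u .
\]
Since $G(u)\leq\ee^{-s-\max(s,\abs u)}$, the last integral is $O(s\ee^{-2s})$.

Now let $t\geq1$. After one integration by parts, it suffices to show
\[
 \int_0^\infty a'(v)b(2s-v)\ee^{\pm\ii tv}\dd v\ll s\ee^{-2s}t^{-1/2}.
\]
We have $a'(v)\ll\ee^{-v}(1+v^{-1/2})$ and $a''(v)\ll\ee^{-v}(1+v^{-3/2})$. The
range $v\leq1/t$ therefore contributes $O(\ee^{-2s}t^{-1/2})$. On
$[1/t,\infty)$ the amplitude tends to zero and has total variation
$O(\ee^{-2s}(t^{1/2}+s))$. A further integration by parts finishes the proof.
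\end{proof}

\subsection{Hecke operators and return numbers}

In this subsection $\Gamma=\PSL_2(\Z)$. Let $\mathcal M_n$ be the set of integer
matrices of determinant $n$, modulo $\pm1$. Choose the $u_j$ to be Hecke
eigenfunctions. Then every $u_\xi$, including the constant function and the
Eisenstein series, satisfies
\[
 n^{-1/2}\sum_{g\in\Gamma\backslash\mathcal M_n}u_\xi(gx)
 =\lambda_\xi(n)u_\xi(x).
\]
The $\lambda_\xi(n)$ are real, and
$\lambda_\xi(n)\lambda_\xi(n')=\sum_{l\mid(n,n')}\lambda_\xi(nn'/l^2)$. Applying
this operator to \eqref{eq:pretrace} yields
\begin{equation}\label{eq:hecke-pretrace}
 \int\widehat k(t_\xi)\lambda_\xi(n)u_\xi(x)\overline{u_\xi(y)}\dd\xi
 =n^{-1/2}\sum_{g\in\mathcal M_n}k(d(gx,y)).
\end{equation}

A \emph{packet} is a function $D(\xi)=\sum_{x\in S}\alpha_xu_\xi(x)$, with
$S\subset\HH$ finite, that has the following two properties.
\begin{enumerate}[label=\textup{(P\arabic*)}]
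\item There is $C_D>0$ such that
\[
 \sum_{x,y\in S}\alpha_x\overline{\alpha_y}\,\#\{g\in\mathcal M_n:gx=y\}
 =C_D\,\theta_D(n),
\]
where $\theta_D$ is real and $\theta_D(1)=1$. Away from finitely many primes,
called bad, $\theta_D$ is multiplicative and $\abs{\theta_D(p^i)}\leq i+1$.
\item There is $A>0$ such that $d(gx,y)\gg n^{-A}$ whenever $x,y\in S$,
$g\in\mathcal M_n$ and $gx\neq y$.
\end{enumerate}

\begin{lemma}[Packets at the two centers]\label{lem:packets}
Let $z,w$ be as in Theorem \ref{thm:modular}. Then $u_\xi(z)$ and $u_\xi(w)$
are finite linear combinations of packets, with coefficients independent of
$\xi$. For each packet $D$ occurring for $z$ and each $D'$ occurring for $w$,
there are real numbers $a\neq b$ and a set $\cP$ of primes, none of them bad,
such that
\[
 \theta_D(p)=a,\quad\theta_{D'}(p)=b\quad(p\in\cP),
 \qquad
 \sum_{p\in\cP,\ p\leq Y}\frac1p\gg\log\log Y\quad(Y\to\infty).
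\]
\end{lemma}

\begin{proof}
We use the theory of quadratic orders as in \cite[\S\S7 and 9]{Cox1989}.
Associate to $x\in\HH$ the lattice $\Lambda_x=\Z+\Z x$. Then
$\#\{g\in\mathcal M_n:gx=y\}$ is the order of the stabilizer $\Gamma_y$ times
the number of sublattices of index $n$ in $\Lambda_x$ that are homothetic to
$\Lambda_y$.

Suppose first that the center is quadratic. Let $F$ be its field and $\cO$ the
ring of multipliers of its lattice. For each class $[\fa]\in\Pic(\cO)$ choose
$x_\fa\in F\cap\HH$ whose lattice is homothetic to $\fa$. The center is
$\Gamma$-equivalent to one of these points. For a character $\chi$ of
$\Pic(\cO)$ put
\[
 D_\chi(\xi)=\sum_{[\fa]}\chi(\fa)u_\xi(x_\fa).
\]
By Fourier inversion, each $u_\xi(x_\fa)$ is a combination of the $D_\chi(\xi)$.
The sublattices of index $n$ in $\fa$ that are homothetic to $\fb$ are the
products $\fc\fa$, where $\fc\subset\cO$ is invertible of norm $n$ and
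$[\fc\fa]=[\fb]$. All the stabilizers have order $\abs{\cO^\times}/2$. Hence
(P1) holds with
\[
 \theta_{D_\chi}(n)=\sum_{N\fc=n}\overline{\chi(\fc)} .
\]
This sum is real because conjugation inverts ideal classes. It is multiplicative
away from the discriminant by unique factorization of ideals prime to the
conductor.

Suppose next that the center $w$ is Diophantine, and put $D(\xi)=u_\xi(w)$. Only
scalar matrices fix $w$. Hence (P1) holds, with $\theta_D$ the indicator
function of the squares.

For (P2) we may assume $d(gx,y)\leq1$. The entries $g_{ij}$ are then
$O(\sqrt n)$, and
\[
 d(gx,y)\gg\abs{gx-y}\gg n^{-1/2}\,
 \bigl\lvert g_{11}x+g_{12}-y(g_{21}x+g_{22})\bigr\rvert .
\]
In the quadratic case, the last expression is a nonzero element of
$\Z+\Z x+\Z y+\Z xy\subset F$, which is discrete. In the Diophantine case it is
$Q(w)$ for a nonzero integer polynomial $Q$ of degree at most two and height
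$O(\sqrt n)$. Both cases give (P2).

It remains to find $\cP$. The ring class field $F_\cO$ is Galois over $\Q$, and
$\Gal(F_\cO/F)\cong\Pic(\cO)$. The elements outside this subgroup are
involutions acting on it by inversion. Let $\rho_\chi$ be the two-dimensional
representation induced from $\chi$. Then
$\theta_{D_\chi}(p)=\operatorname{tr}\rho_\chi(\operatorname{Frob}_p)$ for all
but finitely many $p$, and $\det\rho_\chi$ is the quadratic character of $F$.

If $w$ is quadratic, view the representations attached to $D$ and $D'$ as
representations of one finite Galois group. Their determinants differ, so their
traces differ on some conjugacy class. Let $\cP$ consist of the large primes with
Frobenius in that class. If $w$ is Diophantine, let $\cP$ consist of the large
primes that split completely in the ring class field attached to $z$; then $a=2$
and $b=0$. In both cases Chebotarev's theorem gives the lower bound.
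\end{proof}

\section{Mean squares and the square variation}\label{s:variation}

Define a complex measure on $(0,\infty)$ by
$\dd\sigma(t)=\bc(t)\dd\Pi_{z,w}(t)$. For an integer $k\geq1$ put
\begin{equation}\label{eq:Vk}
 V_k=V_k(z,w):=\sup\sum_i\abs{\sigma(I_i)}^2 .
\end{equation}
The supremum is over finite families of disjoint intervals
$I_i\subset(2^k,2^{k+1}]$, each of length at most $1/k$. We compare $\cE$ with
the trigonometric polynomials
\[
 f_K(s)=m+2\re\sum_{0<\lambda\leq2^K}\bc(\lambda)\Pi_\lambda\,
 \ee^{\ii\lambda s}.
\]

\begin{proposition}[Mean-square approximation]\label{prop:approx}
There is an absolute constant $C$ such that, for each fixed $K\geq1$ and
$R\to\infty$,
\[
 \frac1R\int_R^{2R}\abs{\cE(s)-f_K(s)}^2\dd s
 \leq C\sum_{K\leq k\leq6R}V_k+o_K(1).
\]
\end{proposition}

\begin{proof}
Throughout, $R\leq s\leq2R$. Put $\delta=\ee^{-3R}$ and
$T_R=2^{\lfloor6R\rfloor+1}$, so that $T_R\geq\ee^{4R}$.

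\paragraph{Smoothing.}
Choose a smooth radial $\kappa\geq0$ of integral one, supported in
$r\leq\delta$, with $\lVert\Delta^2\kappa\rVert_1\ll\delta^{-4}$. Then
\[
 \widehat\kappa(t)\ll(1+\delta t)^{-3}\quad(t\geq0),
 \qquad
 \widehat\kappa(t)=1+O_K(\delta)\quad(\abs t\leq2^K).
\]
By \eqref{eq:mehler}, $\widehat\kappa(t)=\int\ee^{\ii tu}\dd\varpi(u)$ for a
positive measure $\varpi$ on $[-\delta,\delta]$ of mass
$\widehat\kappa(0)\leq1$.

Let $N_\delta(s)$ be the left side of \eqref{eq:pretrace} at $(z,w)$, for the
convolution of $\kappa$ with the indicator of the ball of radius $s$. The
triangle inequality gives $N(s-\delta)\leq N_\delta(s)\leq N(s+\delta)$. Since
$N(s)\ll\ee^s$,
\[
 \int_R^{2R}\ee^{-s}\abs{N(s)-N_\delta(s)}^2\dd s
 \ll\int_R^{2R}\bigl(N(s+\delta)-N(s-\delta)\bigr)\dd s
 \ll\delta\ee^{2R}=\ee^{-R}.
\]
We may therefore replace $N$ by $N_\delta$.

\paragraph{Spectral expansion.}
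Apply \eqref{eq:pretrace} with transform $h_s\widehat\kappa$. The terms with
$t_j\in\ii[0,1/2]$ give $M(s)+O(\delta\ee^s)$. In the remaining terms use Lemma
\ref{lem:ball}. By \eqref{eq:weyl}, its error term contributes
\[
 \ll R\ee^{-2R}\int(1+t)^{-3/2}(1+\delta t)^{-3}\dd\abs{\Pi_{z,w}}(t)
 \ll R\ee^{-2R}\delta^{-1/2}=R\ee^{-R/2}.
\]
The frequencies $t>T_R$ contribute $O(\delta^{-3}T_R^{-5/2})=O(\ee^{-R})$. Hence,
uniformly in $s$,
\begin{equation}\label{eq:expansion}
 \ee^{-s/2}\bigl(N_\delta(s)-M(s)\bigr)
 =\int_{(0,T_R]}2\re\bigl(\bc(t)\ee^{\ii ts}\bigr)\widehat\kappa(t)
 \dd\Pi_{z,w}(t)+o(1).
\end{equation}

\paragraph{Low frequencies.}
For $t\leq2^K$ we have $\re(\bc(t)\ee^{\ii ts})\ll_Ks$, so replacing
$\widehat\kappa$ by $1$ costs $O_K(R\delta)$. The atoms then give $f_K(s)-m$.
The continuous spectrum gives
\[
 \frac1{4\pi}\int_{-2^K}^{2^K}2\re\bigl(\bc(t)\ee^{\ii ts}\bigr)g(t)\dd t,
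 \qquad
 g(t)=\sum_\fa E_\fa(z,\tfrac12+\ii t)\overline{E_\fa(w,\tfrac12+\ii t)} .
\]
The function $g$ is smooth. The pole of $\bc$ contributes $4\sin(ts)/t$ to the
first factor. By the Dirichlet integral and the Riemann--Lebesgue lemma, the
expression tends to $g(0)=m$ as $s\to\infty$. Thus the range $t\leq2^K$ in
\eqref{eq:expansion} contributes $f_K(s)+o_K(1)$.

\paragraph{High frequencies.}
Let $\sigma'$ be the restriction of $\sigma$ to $(2^K,T_R]$, and put
$S(s)=\int\ee^{\ii ts}\dd\sigma'(t)$. The rest of \eqref{eq:expansion} equals
$2\re\int S(s+u)\dd\varpi(u)$. By Minkowski's inequality, its norm in
$L^2([R,2R])$ is at most twice the norm of $S$ in $L^2([-3R,3R])$.

We now follow Gallagher \cite{Gallagher1970}. Put $\eta=1/(6R)$. The Fourier
transform of $t\mapsto\sigma'((t-\eta,t])$ has modulus
$\abs{S(s)}\cdot\abs{2\sin(\eta s/2)/s}$. The second factor is at least
$\eta/2$ for $\abs s\leq3R$. Plancherel's theorem gives
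\[
 \frac1R\int_{-3R}^{3R}\abs{S(s)}^2\dd s
 \ll\frac1\eta\int_0^\eta\sum_{l\in\Z}
 \bigl\lvert\sigma'\bigl((v+(l-1)\eta,\,v+l\eta]\bigr)\bigr\rvert^2\dd v .
\]
For fixed $v$ the intervals are disjoint. Each meets at most two of the blocks
$(2^k,2^{k+1}]$ with $K\leq k\leq6R$, and $\eta\leq1/k$ for these $k$. The inner
sum is therefore at most $2\sum_{K\leq k\leq6R}V_k$.
\end{proof}

\begin{corollary}[Criterion for regularity]\label{cor:criterion}
If $\sum_kV_k(z,w)<\infty$, then $(z,w)$ is regular.
\end{corollary}

\begin{proof}
The function $\cE$ is locally bounded. Summing Proposition \ref{prop:approx}
over dyadic ranges gives
\begin{equation}\label{eq:B2}
 \limsup_{R\to\infty}\frac1R\int_0^R\abs{\cE-f_K}^2\dd s
 \leq C\sum_{k\geq K}V_k\longrightarrow0\qquad(K\to\infty).
\end{equation}
The mean square of $f_K-m$ is
$2\sum_{0<\lambda\leq2^K}\abs{\bc(\lambda)}^2\Pi_\lambda^2$. These sums converge
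as $K\to\infty$, as one sees by taking one-point intervals in \eqref{eq:Vk}. The
triangle inequality, \eqref{eq:B2} and \eqref{eq:c} now give
\eqref{eq:variance}.

Each $f_K$ has a limiting distribution by the Kronecker--Weyl theorem. For
bounded Lipschitz $F$, \eqref{eq:B2} shows that the averages of $F(\cE)$
converge, to the limit in $K$ of the means of $F(f_K)$. The distributions of
$\cE$ on $[0,R]$, $R\geq1$, have bounded second moments and so are tight. They
therefore converge weakly to a probability measure.
\end{proof}

\section{The automorphic kernel}\label{s:kernel}

Fix a smooth, real, even function supported in $[-1/2,1/2]$ whose Fourier
transform $\psi_0$ is nonnegative on $\R$ and at least $1$ on $[-1,1]$. A
multiple of the convolution square of a nonnegative even bump will do. The
following is the rank-one form of the peak in \cite{Lutsko2026}. We include the
proof because we need its dependence on the distance, and we apply it to the
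whole spectrum.

\begin{proposition}[Positive peak]\label{prop:peak}
For $\tau,L\geq1$ there is a smooth radial function $\Phi=\Phi_{\tau,L}$,
supported in $r\leq L$, such that
\begin{align}
 \widehat\Phi(t)&\geq0 &&(t\in\R\cup\ii\R),\label{eq:peak-pos}\\
 \widehat\Phi(t)&\geq1 &&(t\in\R,\ \abs{t-\tau}\leq1/L),\label{eq:peak-one}\\
 \abs{\Phi(r)}&\ll\frac\tau L(1+\tau r)^{-1/2} &&(r\geq0),\label{eq:peak-size}
\end{align}
with an absolute implied constant.
\end{proposition}

\begin{proof}
Put $\psi(t)=\psi_0(L(t-\tau))+\psi_0(L(t+\tau))$ and $\widehat\Phi=\psi^2$. The
function $\psi$ is the Fourier transform of a real even function supported in
$[-L/2,L/2]$, so it is real on both axes. This gives the support condition and
\eqref{eq:peak-pos}. Property \eqref{eq:peak-one} follows from the choice of
$\psi_0$. For $t\geq0$,
\[
 \psi(t)^2\ll(1+L\abs{t-\tau})^{-4},
 \qquad
 t(1+tr)^{-1/2}\leq(1+\abs{t-\tau})\,\tau(1+\tau r)^{-1/2}.
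\]
Insert these bounds and Lemma \ref{lem:decay} into \eqref{eq:inversion} to obtain
\eqref{eq:peak-size}.
\end{proof}

\subsection{Windows of logarithmic width}

\begin{lemma}[Narrow windows]\label{lem:window}
Let $T=2^k$ with $k\geq1$, and let $I\subset(T,2T]$ be an interval.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\abs I\leq1$, then $\nu_x(I)\ll T$, uniformly for $x$ in a compact set.
\item If $\abs I\leq1/k$, then $\nu_x(I)\ll_xT/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pick $\tau\in I$. If $\abs I\leq1/L$, then \eqref{eq:pretrace},
\eqref{eq:peak-pos} and \eqref{eq:peak-one} give
\[
 \nu_x(I)\leq\sum_{\gamma\in\Gamma}\Phi_{\tau,L}(d(x,\gamma x)).
\]
For (i) take $L=1$. The number of nonzero terms is bounded for $x$ in a compact
set, and each is $O(\tau)$.

For (ii) take $L=\max(1,\frac12\log\tau)$, so that $k\ll L\leq k$. The finite
stabilizer of $x$ contributes $O(\tau/L)$. Every other $\gamma$ moves $x$ by at
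least a fixed positive distance, so its term is $O(\tau^{1/2}/L)$. There are
$O(\ee^L)=O(\tau^{1/2})$ such terms.
\end{proof}

\subsection{Localization in the Hecke eigenvalues}

Now let $\Gamma=\PSL_2(\Z)$. The next proposition applies Tur\'an's moment method
to the spectral measure of a packet.

\begin{proposition}[Separation of packets]\label{prop:separation}
Let $D,D'$ be a pair of packets from Lemma \ref{lem:packets}. For every
sufficiently large $T$ there is a measurable set $\cA$ of spectral points such
that
\[
 \int_{\xi\in\cA,\ T<t_\xi\leq2T}\abs{D(\xi)}^2\dd\xi
 +\int_{\xi\notin\cA,\ T<t_\xi\leq2T}\abs{D'(\xi)}^2\dd\xi
 \ll\frac{T^2}{(\log\log T)^2}.
\]
\end{proposition}

\begin{proof}
Define a kernel $\Psi$ by $\widehat\Psi(t)=\psi_0(t/2T)^2$. This transform is
nonnegative on the whole spectrum and at least $1$ on $[0,2T]$. The kernel is
supported in $r\leq1/(2T)$, and $\Psi(0)\asymp T^2$ by \eqref{eq:inversion}.

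By (P2), there is $\epsilon>0$ with the following property. For large $T$ and
$n\leq T^{4\epsilon}$, only matrices with $gx=y$ contribute to
\eqref{eq:hecke-pretrace} when $x,y$ are points of $D$, and likewise for $D'$.
Put
\[
 \dd P_D(\xi)=\frac{\widehat\Psi(t_\xi)\abs{D(\xi)}^2}{C_D\Psi(0)}\dd\xi,
\]
and write $\EE$ for integration against $P_D$. Property (P1) gives the exact
identity
\begin{equation}\label{eq:exact}
 \EE\,\lambda_\xi(n)=\theta_D(n)\,n^{-1/2}\qquad(n\leq T^{4\epsilon}).
\end{equation}
The case $n=1$ shows that $P_D$ is a probability measure.

Take $\cP,a,b$ from Lemma \ref{lem:packets}. In the sums below, $p$ and $p'$ run
over the primes of $\cP$ up to $T^\epsilon$. Set
\[
 H=\sum_p\frac1p\gg\log\log T,
 \qquad
 X(\xi)=\sum_p\frac{\lambda_\xi(p)}{\sqrt p},
 \qquad
 X_p(\xi)=\frac{\lambda_\xi(p)}{\sqrt p}-\frac ap .
\]
By the Hecke relations, $X_p^i$ is a linear combination of
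$\lambda_\xi(1),\lambda_\xi(p),\dots,\lambda_\xi(p^i)$. Both $\lambda_\xi$ and
$\theta_D$ are multiplicative. So \eqref{eq:exact} shows that
\[
 \EE\prod_pX_p^{i_p}=\prod_p\EE X_p^{i_p}
 \qquad\text{whenever}\quad\sum_pi_p\leq4 .
\]
It also shows that $\EE X_p=0$ and that $\EE X_p^i\ll p^{-i/2}$ for $i\leq4$.
Therefore
\[
 \EE(X-aH)^4=\sum_p\EE X_p^4+3\sum_{p\neq p'}\EE X_p^2\,\EE X_{p'}^2\ll H^2 .
\]
The same computation for $D'$ gives $\int(X-bH)^4\dd P_{D'}\ll H^2$.

Let $\cA=\{\xi:\abs{X(\xi)-aH}\geq\abs{a-b}H/2\}$. Outside $\cA$ we have
$\abs{X-bH}\geq\abs{a-b}H/2$. Markov's inequality gives $P_D(\cA)\ll H^{-2}$ and
$P_{D'}(\cA^{\mathrm c})\ll H^{-2}$. Multiplying by $\Psi(0)\asymp T^2$ proves the
claim.
\end{proof}

\section{Proof of the theorems}\label{s:proofs}

Throughout this section $T=2^k$. On $(T,2T]$ we have
$\abs{\bc(t)}^2\asymp T^{-3}$ by \eqref{eq:c}.

\subsection{Proof of the logarithmic bound}

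For a family $(I_i)$ as in \eqref{eq:Vk}, Lemma \ref{lem:window}(ii) and
\eqref{eq:weyl} give
\begin{equation}\label{eq:harmonic}
 \sum_i\abs{\sigma(I_i)}^2\ll T^{-3}\sum_i\nu_z(I_i)\nu_w(I_i)
 \ll T^{-3}\cdot\frac Tk\cdot T^2=\frac1k .
\end{equation}
Thus $V_k\ll1/k$. The function $f_1$ is bounded, so Proposition
\ref{prop:approx} with $K=1$ yields $\int_R^{2R}\abs\cE^2\dd s\ll R\log R$ for
large $R$. Summing over dyadic ranges proves Theorem \ref{thm:log}.

\subsection{The modular surface}

Let $z,w$ be as in Theorem \ref{thm:modular}, and let $(I_i)$ be as in
\eqref{eq:Vk}. By Lemma \ref{lem:packets},
\[
 \abs{\sigma(I_i)}^2\ll T^{-3}\sum_{D,D'}
 \Bigl(\int_{t_\xi\in I_i}\abs{D(\xi)D'(\xi)}\dd\xi\Bigr)^2,
\]
where the sum is over finitely many pairs of packets. Fix a pair, and let $\cA$
be given by Proposition \ref{prop:separation}. Each packet involves finitely many
fixed points. By Lemma \ref{lem:window}(ii), the integrals of $\abs D^2$ and
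$\abs{D'}^2$ over $t_\xi\in I_i$ are therefore $O(T/k)$. Applying
Cauchy--Schwarz separately on $\cA$ and on its complement gives
\[
 \Bigl(\int_{t_\xi\in I_i}\abs{DD'}\dd\xi\Bigr)^2
 \ll\frac Tk\Bigl(\int_{\xi\in\cA,\ t_\xi\in I_i}\abs D^2\dd\xi
 +\int_{\xi\notin\cA,\ t_\xi\in I_i}\abs{D'}^2\dd\xi\Bigr).
\]
Sum over the disjoint intervals and use Proposition \ref{prop:separation}. For
large $k$ we obtain
\[
 V_k\ll T^{-3}\cdot\frac Tk\cdot\frac{T^2}{(\log k)^2}=\frac1{k(\log k)^2}.
\]
This is summable, so Corollary \ref{cor:criterion} proves Theorem
\ref{thm:modular}.

\subsection{The exceptional set}

Fix $\Gamma$ and $z$, and write $\sigma_w$ for the measure $\sigma$ attached to
$(z,w)$. For bounded $I\subset(2,\infty)$, the function $w\mapsto\sigma_w(I)$ is
continuous. Hence $V_k(z,\cdot)$ is lower semicontinuous, and
$Z=\{w:\sum_kV_k(z,w)=\infty\}$ is a Borel set. By Corollary
\ref{cor:criterion}, it suffices to prove that $Z$ has dimension zero.

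Suppose it does not. Frostman's lemma \cite[Theorem~8.8]{Mattila1995} gives
$0<\alpha<1/2$ and a compactly supported probability measure $\mu$ on $Z$ such
that every ball of radius $r$ has measure $O(r^\alpha)$. We show that
\begin{equation}\label{eq:generic-goal}
 \int V_k(z,w)\dd\mu(w)\ll k^2\,2^{-\alpha k}.
\end{equation}
Then $\sum_kV_k$ is finite $\mu$-almost everywhere, which is a contradiction.

Put $\dd\omega=\abs{\bc}^2\dd\nu_z$, so that $\omega((T,2T])\ll T^{-1}$. Divide
$(T,2T]$ into unit intervals $J=(\tau,\tau+1]$.

\paragraph{A single interval.}
We claim that every interval $I\subset J$ satisfies
\begin{equation}\label{eq:restriction}
 \int\abs{\sigma_w(I)}^2\dd\mu(w)\ll T^{1-\alpha}\omega(I).
\end{equation}
Let $\mathcal K(x,y)=\sum_\gamma\Phi_{\tau,1}(d(x,\gamma y))$. For $x,y$ in the
support of $\mu$, only a fixed finite set of $\gamma$ contributes. By
\eqref{eq:peak-size} and the ball condition,
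\[
 \int\abs{\mathcal K(x,y)}\dd\mu(y)
 \ll T\sum_{l\geq0}2^{-l/2}(2^l/T)^\alpha\ll T^{1-\alpha}.
\]
Let $g$ be a unit vector in $L^2(\mu)$. Cauchy--Schwarz, \eqref{eq:peak-pos},
\eqref{eq:peak-one} and \eqref{eq:pretrace} give
\begin{align*}
 \Bigl\lvert\int\sigma_w(I)g(w)\dd\mu(w)\Bigr\rvert^2
 &\leq\omega(I)\int\widehat\Phi_{\tau,1}(t_\xi)
 \Bigl\lvert\int u_\xi\overline g\dd\mu\Bigr\rvert^2\dd\xi\\
 &=\omega(I)\iint\mathcal K(x,y)\overline{g(x)}g(y)\dd\mu(x)\dd\mu(y).
\end{align*}
Schur's test bounds the double integral by $O(T^{1-\alpha})$. This proves
\eqref{eq:restriction}.

\paragraph{Families of intervals.}
The family in \eqref{eq:Vk} depends on $w$. We handle this by the dyadic argument
of Rademacher and Menshov; compare \cite{LewkoLewko2012}. Cutting at the
quantiles of $\omega$, split $J$ into at most $2T$ consecutive pieces. Each piece
is either a point or an interval of $\omega$-measure at most $\omega(J)/T$. Number
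the pieces in order. A \emph{block} is the union of the pieces whose numbers lie
in a dyadic range $(l2^i,(l+1)2^i]$. There are $O(k)$ levels $i$, and the blocks
of one level partition $J$.

An interval $I\subset J$ is a disjoint union of $O(k)$ blocks and at most two
proper subintervals $I'$ of pieces. For such an $I'$,
\[
 \abs{\sigma_w(I')}^2\leq\omega(I')\nu_w(I')\leq T^{-1}\omega(J)\nu_w(I').
\]
Disjoint intervals use distinct blocks and disjoint subintervals. Also
$\nu_w(J)\ll T$ on the support of $\mu$, by Lemma \ref{lem:window}(i). Hence every
finite disjoint family in $J$ satisfies
\[
 \sum_i\abs{\sigma_w(I_i)}^2\ll k\sum_{\text{blocks }B}\abs{\sigma_w(B)}^2
 +\omega(J).
\]
The right side does not depend on the family. By \eqref{eq:restriction}, its
integral against $\mu$ is $O(k^2T^{1-\alpha}\omega(J))$.

Each interval in \eqref{eq:Vk} meets at most two of the intervals $J$. Summing over
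$J$ and using $\omega((T,2T])\ll T^{-1}$ gives \eqref{eq:generic-goal}. This proves
Theorem \ref{thm:generic}.

\subsection{Why the proof stops short of the diagonal}\label{s:diagonal}

When $z=w$, the series in \eqref{eq:variance} converges exactly when
\begin{equation}\label{eq:diagonal}
 \sum_{\lambda>1}\lambda^{-3}\,\nu_z(\{\lambda\})^2<\infty .
\end{equation}
The window estimate alone cannot prove this. Lemma \ref{lem:window} allows a
measure with $\asymp kT$ equally spaced atoms in each block $(T,2T]$, each of mass
$\asymp T/k$. For such a measure \eqref{eq:harmonic} is sharp, and
\eqref{eq:diagonal} diverges like $\sum1/k$. Hecke separation does not apply,
because the two centers give the same packets.

A proof of regularity on the diagonal must therefore rule out this clustering of
eigenvalues. That would improve, on average, the bound
$\nu_z(\{\lambda\})\ll\lambda/\log\lambda$ coming from B\'erard's estimate. We do
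not know how to do so for any $\Gamma$.

\paragraph{AI use declaration.}
This paper, including its proofs, was written by an AI system. It has not been
refereed.

\end{document}
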